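\documentclass[11pt]{article}

\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rk}{\mathsf{rk}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\NP}{\mathbf{NP}}
\newcommand{\PNP}{\mathbf{P^{NP}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\T}{\mathsf{T}}

\title{Polynomial Lower Bounds for Static Linear Data Structures\\ Using an NP Oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove unconditional polynomial lower bounds for static linear data structures, for problems constructed in $\PNP$. Over every finite field, for every constant $K$ and infinitely many $n$, we construct $n^2$ linear queries to an $n$-element database for which every linear data structure with space $Kn$ has query time $n^{\Omega(1)}$. Cell sampling gives only $\Omega(\log n)$ in this regime, and Dvir, Golovnev and Weinstein (2019) identified matrix rigidity as an obstacle to passing $\log^2 n$, even in $\PNP$.

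We construct the corresponding rigid matrices as well. For every $\alpha<1/6$ we obtain $N\times N$ matrices in $\PNP$ at distance $N^{2-\alpha/2-\eps}$ from rank $N^{\alpha}$, where earlier constructions give $N^{2-\alpha+o(1)}$. When query time counts group operations, we also prove a polynomial lower bound against any polynomial space. The proofs rest on two new tools: a way to evaluate arbitrary Boolean circuits on low-rank matrices with a certified bound on the error, and a reduction from rigidity to data structure lower bounds.
\end{abstract}

\section{Introduction}

A static data structure stores a database $x$ of $n$ elements in $s$ memory cells, and answers each of $m$ possible queries by reading at most $t$ cells. For many problems, such as range counting and polynomial evaluation, the queries are linear functions of $x$ over a field $\F$. The problem is then a matrix $M\in\F^{m\times n}$, and the natural solutions are linear too: the memory holds $Bx$ for some $B\in\F^{s\times n}$, and each answer is a linear combination of $t$ cells. Thus a \emph{linear data structure} is a factorization $M=AB$ in which every row of $A$ has at most $t$ non-zero entries.

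By counting, a random matrix with $m=n^2$ rows requires $t=\Omega(n/\log n)$ unless $s=\Omega(m)$. The challenge is to find a hard matrix deterministically. The standard tool is cell sampling~\cite{Sie04,PTW10,Lar12}, which gives
\begin{equation}\label{eq:sampling}
t\geq\Omega\left(\frac{\log(m/n)}{\log(s/n)}\right).
\end{equation}
For linear space and polynomially many queries this is $\Omega(\log n)$, exponentially smaller than the bound for random matrices.

Dvir, Golovnev and Weinstein~\cite{DGW19} gave a reason for this gap. They showed that a lower bound of $\omega(\log^2 n)$ against space $(1+\eps)n$ would produce rigid matrices beyond all known constructions. Their reduction runs in polynomial time with an $\NP$ oracle, so the obstacle applies even when the hard problem may be constructed in $\PNP$. In this paper we prove a polynomial lower bound in that setting.

\paragraph{Matrix rigidity.}
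A matrix is rigid if it is far, in Hamming distance, from every matrix of low rank~\cite{Val77}. The classical explicit $N\times N$ matrices are at distance $\Omega(\frac{N^2}{r}\log\frac Nr)$ from rank $r$~\cite{Fri93,SSS97}. With an $\NP$ oracle, Alman and Chen~\cite{AC19} and Bhangale, Harsha, Paradise and Tal~\cite{BHPT20} reach distance $\Omega(N^2)$ for infinitely many $N$, but only for ranks up to $2^{O(\log N/\log\log N)}$.

The form of rigidity that arises in~\cite{DGW19} is the rectangular one of Alon, Panigrahy and Yekhanin~\cite{APY09}. One asks for $m$ vectors in $\F^n$ that are not all within distance $t$ of a single subspace of dimension, say, $n/3$. For $m=n^{O(1)}$ their construction achieves $t=\Omega(\log n)$. An explicit construction with $t=\omega(\log n)$ is listed as an open problem in~\cite{Vol26}.

\subsection{Our results}

Throughout, $\F$ is a fixed finite field. As in~\cite{DGW19,AC19}, a family of matrices is in $\PNP$ if a polynomial-time algorithm with an $\NP$ oracle prints its members for infinitely many sizes. Our main result is the following (see Theorem~\ref{thm:ds} for the full statement).

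\begin{theorem}[Main Theorem]\label{thm:intro-ds}
For every constant $K$ there are $\delta>0$ and a $\PNP$ family of matrices $M\in\F^{n^2\times n}$ such that every linear data structure for $M$ with space $Kn$ has query time $t>n^{\delta}$.
\end{theorem}

The number of queries can be lowered. For any $4K^2n\le m\le n^2$ we obtain $t>(m/n)^{\delta}$, which improves~\eqref{eq:sampling} exponentially throughout this range. Theorem~\ref{thm:intro-ds} establishes the polynomial lower bound that~\cite{DGW19} take as a hypothesis, so their reduction now yields rigid matrices unconditionally. A direct argument gives a much better exponent (see Theorem~\ref{thm:rigid} and Corollary~\ref{cor:square}).

\begin{theorem}[Rigidity]\label{thm:intro-rigid}
For all constants $\eps>0$ and $0<\alpha<1/6$, the following are in $\PNP$:
\begin{enumerate}
\item a list of at most $n^6$ vectors in $\F^n$ whose average distance from every subspace of dimension at most $(1/2-\eps)n$ exceeds $n^{1/2-\eps}$;
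\item an $N\times N$ matrix at distance at least $N^{2-\alpha/2-\eps}$ from every matrix of rank at most $N^\alpha$.
\end{enumerate}
\end{theorem}

In terms of the rank $r=N^\alpha$, the second item replaces the distance $N^2/r$ by roughly $N^2/\sqrt r$.

\smallskip
Our third result concerns larger space. In the group model one may charge the query algorithm for each addition and subtraction that it performs. An algorithm that makes fewer than $t$ operations combines at most $t$ cells, with integer coefficients of absolute value at most $2^t$. With this restriction we can handle any polynomial space, and the memory may still hold arbitrary real linear forms (see Theorem~\ref{thm:group}).

\begin{theorem}[Polynomial Space, Informal]\label{thm:intro-group}
For every constant $c$ there is a $\PNP$ family of $0/1$ matrices with $n$ columns and $n^{O(c)}$ rows, for which every data structure in the group model with space $n^c$ makes $\Omega(n^{1/10})$ operations on some query.
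\end{theorem}

\paragraph{Related work.}
Golovnev, Posobin, Regev and Weinstein~\cite{GPRW20} proved a polynomial lower bound against linear space for a range counting problem in the group model. Their argument uses Diophantine approximation and has no evident analogue over finite fields. In the cell-probe model, Korten, Pitassi and Impagliazzo~\cite{KPI25} improved the constant in~\eqref{eq:sampling}, and Ko~\cite{Ko25} proved $t=\Omega(\log(m/s))$ for a random linear problem with polynomially many queries. Natarajan Ramamoorthy and Rashtchian~\cite{NR20} showed that rectangular rigidity is equivalent to lower bounds for \emph{systematic} linear data structures. We know of no earlier polynomial lower bound against linear space over a finite field, for polynomially many queries constructed in $\PNP$.

Recent work based on the asymptotic spectrum of tensors gives new bounds for fully explicit matrices; see Tomar~\cite{Tom26} and the references there. Assuming a theorem from an OpenAI preprint, it yields rigidity $(N^2/r)\,2^{\Omega(\sqrt{\log r})}$ for all ranks up to $\Omega(N)$, and a lower bound of $N^{(1+\sqrt2)/2}$ for depth-two linear circuits. Those results need no oracle and reach higher ranks than ours. At polynomial rank their gain over $N^2/r$ is subpolynomial, whereas ours is polynomial. (Iterating our Lemma~\ref{lem:product} against the depth-two bound would give the first item of Theorem~\ref{thm:intro-rigid} with distance $n^{0.2}$.) Our proofs do not use this work.

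We use the algorithmic method of Williams~\cite{Wil13}, which Alman and Chen~\cite{AC19} brought to rigidity. Their proof already feeds a non-rigidity assumption back into the construction. The closest work in overall structure is that of Chukhin, Gajulapalli, Golovnev and Mihajlin~\cite{CGGM26}. They turn small arithmetic circuits into a nondeterministic unsatisfiability algorithm, and conclude that one of two lower bounds holds. In our argument both alternatives lead to the same conclusion, by a theorem of Je\v{r}\'abek~\cite{Jer04} and Korten~\cite{Kor21}.

\subsection{Technical Overview}

Consider a verifier that checks proofs that a Boolean circuit has few satisfying assignments, and runs polynomially faster than exhaustive search. Given such a verifier, the algorithmic method finds, in $\PNP$, either an unsatisfiable circuit with no proof or a truth table of high circuit complexity. The truth table can be converted into any of the matrices we want. It is therefore enough to design a verifier for which a proof can be written whenever certain matrices are easy. We then try to write a proof for the circuit that has none, and output the matrix at which the attempt fails.

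\paragraph{Evaluating circuits on low-rank matrices.}
Split the input of the circuit into two halves, so that each gate computes an $m\times m$ matrix. The proof lists a rank-$r$ approximation of every gate, where $r=m^{1/6}$. A NAND gate takes an entrywise product, which raises the rank to about $r^2$, so the prover must bring the rank back down. The difficulty is to convince the verifier that this changes few entries. It cannot afford to inspect all $m^2$ entries for each gate, and it has no randomness.

Suppose that the current matrix is $UV^\T$, where $U$ and $V$ have $w$ columns, and that neither factor is rigid. Write $U=L_1+S_1$ and $V=L_2+S_2$, where $L_i$ has rank at most $w/3$ and $S_i$ has $t\ll\sqrt w$ non-zero entries per row. Then
\[
UV^\T=\left(L_1V^\T+S_1L_2^\T\right)+S_1S_2^\T .
\]
The first term has rank at most $2w/3$. After a few heavy columns are removed, the second term has density $O(t^2/w)$. The verifier can \emph{certify} this by counting the non-zero entries in the columns of $S_1$ and $S_2$. All checks involve only the thin factors and take time $m\cdot w^{O(1)}$. Repeating the step restores rank $r$, and Theorem~\ref{thm:intro-rigid} follows.

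The outline resembles dimension reduction in homomorphic encryption~\cite{BV11}. The vanishing inner product of two sparse vectors is the idea behind Alekhnovich's cryptosystem~\cite{Ale03}, and the removal of heavy columns is standard in the study of depth-two circuits~\cite{Pud94}.

\paragraph{From data structures to non-rigidity (Theorem~\ref{thm:intro-ds}).}
A data structure $U=AB$ makes one factor very sparse, because $UV^\T=A(VB^\T)^\T$. It remains to show that the other factor is close to a low-rank matrix, and a weak bound on the distance will do. A data structure does not give this directly, since it changes the basis. Our second tool overcomes this, and is a converse to the reduction of~\cite{DGW19}.

\begin{theorem}[Rigidity Implies Data Structure Lower Bounds, Theorem~\ref{thm:converse}, Informal]
For all $K$ and $\rho>0$ there is $\eps>0$ with the following property. Given vectors in $\F^w$ that are not all within distance $w^{1-\eps}$ of a subspace of dimension $\rho w$, one can construct in $\PNP$ a linear problem on $n\le w$ inputs that requires query time $w^\eps$ with space $Kn$.
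\end{theorem}

To see the idea, split each vector into two parts $(P,R)$. We would like to change a few entries of $P$ so that $R$ becomes a linear function of it, as in steganography with covering codes~\cite{Cra98}. That is, we want $R=(P+A)B$ with $A$ sparse. This asks for a data structure $B$ for the queries $R-PB$, which themselves depend on $B$.

We break the circularity with two data structures of different sizes. Split each vector into three parts $(P,Q,R)$ and arrange each part as a matrix. The larger data structure $C$ acts on the left and is chosen first, so that $P=CE$ with $E$ very sparse. The smaller one $B$ acts on the right and is chosen second, so that $R-CQ=AB$ with $A$ sparse. Then
\[
R=(P+A)B+C(Q-EB).
\]
Since $B$ is small, $EB$ is still sparse. So a sparse change moves every vector into one subspace, whose dimension is smaller by a constant factor. A constant number of such steps, at rapidly growing scales, brings the dimension down to $\rho w$.

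\section{Discussion: Scope of the Lower Bounds}

Theorem~\ref{thm:intro-ds} applies to every deterministic cell-probe data structure whose cells hold linear functions of $x$, even if the query algorithm is adaptive and non-linear. Indeed, consider the cells read by a query when $x=0$. Every $x$ on which these cells vanish receives the answer $0$, so the query lies in their span. The theorem also applies to arbitrary preprocessing with a non-adaptive linear query algorithm, by the linearization in~\cite{JS11,DGW19}. For $\F=\F_2$, reduction modulo $2$ extends it to factorizations over the integers with coefficients of any size.

Several problems remain open. We do not know how to remove the oracle, or how to treat data structures in which both stages are non-linear. The exponent in Theorem~\ref{thm:intro-ds} is $\delta=2^{-O(K\log 2K)}$, so over finite fields we obtain nothing for space $n^{1.01}$. Finally, Theorem~\ref{thm:intro-rigid} reaches neither Valiant's parameters nor distance $\Omega(N^2)$ at polynomial rank.

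\section{Organization}

Section~\ref{sec:prelim} gives the definitions and the known results that we use. Section~\ref{sec:blocks} develops the two new tools, and Section~\ref{sec:results} derives Theorems~\ref{thm:intro-ds}--\ref{thm:intro-group}. Appendix~\ref{app:known} proves the required forms of two known lemmas.

\section{Setup and Preliminaries}\label{sec:prelim}

An \emph{oracle algorithm} is a deterministic algorithm with an $\NP$ oracle. Running times refer to random-access machines, and logarithms are to base $2$.

Each construction receives an integer $k$, which is assumed to be large in terms of $\F$ and the other constants. It runs in time $2^{O(k)}$ and prints a matrix with $n=2^{\Theta(k)}$ columns. This defines a $\PNP$ family: on input $1^n$, try every $k=O(\log n)$ and keep an output with $n$ columns, if there is one. The successful values of $n$ meet every interval $[x,x^{O(1)}]$ with $x$ large.

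\subsection{Linear Data Structures and Rigidity}

We write $|X|$ for the number of non-zero entries of $X$. A matrix is \emph{$t$-sparse} if each of its rows has at most $t$ non-zero entries; here $t$ need not be an integer. The product of a $t$-sparse matrix and a $t'$-sparse matrix is $tt'$-sparse.

\begin{definition}[Linear data structure]
An \emph{$(s,t)$ data structure} for $M\in\F^{m\times n}$ is a factorization $M=AB$, where $B\in\F^{s\times n}$ and $A\in\F^{m\times s}$ is $t$-sparse.
\end{definition}

If $M$ has no $(Kn,t)$ data structure and $K\ge1$, then $n>t$, since one can always store the database itself.

\begin{definition}[Rigidity]
A matrix $M\in\F^{m\times n}$ is \emph{$(r,t)$-rigid} if there is no decomposition $M=L+S$ with $\rk(L)\le r$ and $|S|\le tm$. It is \emph{$(r,t)$-row rigid} if there is no such decomposition in which $S$ is $t$-sparse.
\end{definition}

Rigidity implies row rigidity. A polynomial-time oracle algorithm can decide whether a factorization or decomposition with given parameters exists, and can find one if it does.

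\subsection{Hard Strings and Verifiers}

Boolean circuits consist of NAND gates of fan-in two, and their size counts inputs as gates. The \emph{complexity} of a string of length $2^j$ is the least size of a circuit with that truth table. A \emph{hard string} is a string of length $2^{O(k)}$ and complexity $2^{\Omega(k)}$.

\begin{lemma}[\cite{Jer04,Kor21}]\label{lem:avoid}
There are a constant $c_0$ and a polynomial-time oracle algorithm that, given a circuit $G\colon\{0,1\}^p\to\{0,1\}^{2p}$ of size $\sigma$ and a string of length $2^j\geq 2$ and complexity greater than $c_0\sigma j$, finds a string outside the range of $G$.
\end{lemma}

\begin{corollary}\label{cor:hardstring}
Fix an integer $K\ge1$ and $0<\eps<1/2$. Given a hard string, an oracle algorithm can construct in time $2^{O(k)}$ a matrix in $\F^{n^2\times n}$, with $n=2^{\Theta(k)}$, that is $((1/2-\eps)n,\sqrt n)$-rigid and has no $(Kn,\sqrt n)$ data structure.
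\end{corollary}

\begin{proof}
Let $q=|\F|$ and $p=\lfloor\frac12n^3\log q\rfloor$, and identify $n^2\times n$ matrices with the non-negative integers below $q^{n^3}$. A matrix that lacks one of the two properties is described by its decomposition or factorization, using at most $(1/2-\eps)n^3\log q+O(n^{2.5}\log n)\le p$ bits. Let $G$ map a description to the corresponding integer modulo $2^{2p}$. This circuit has size $n^{O(1)}$, so Lemma~\ref{lem:avoid} applies when $n$ is a sufficiently small power of $2^k$. It returns an integer below $2^{2p}\le q^{n^3}$ whose matrix has no such description.
\end{proof}

\begin{definition}[Verifier]\label{def:verifier}
Let $\ell=c_1k$ for an integer constant $c_1\ge2$. A \emph{verifier} is a deterministic algorithm that receives a circuit $C$ with $\ell$ inputs and size at most $2^k$, together with a string $\pi$ of length $2^{\ell-k}$. It runs in time $O(2^{\ell-k})$, and it accepts only if $C$ outputs $1$ on at most half of its inputs. An accepted string $\pi$ is a \emph{proof} for $C$.
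\end{definition}

Shorter proofs are padded with zeros. The definition does not require any circuit to have a proof. The next lemma is the algorithmic method~\cite{Wil13}, in the constructive form introduced by Chen, Lyu and Williams~\cite{CLW20}.

\begin{lemma}\label{lem:refuter}
For every verifier there is an oracle algorithm that, given $k$, runs in time $2^{O(k)}$ and outputs either a hard string, or an unsatisfiable circuit with $\ell$ inputs and size at most $2^k$ that has no proof.
\end{lemma}

We also need fast rectangular matrix multiplication.

\begin{proposition}[\cite{Cop82}; see also \cite{Wil14,AC19}]\label{prop:mm}
Over a fixed finite field, the product of an $m\times r$ matrix and an $r\times m$ matrix with $r\le m^{0.17}$ can be computed deterministically in time $m^{2+o(1)}$.
\end{proposition}

\section{Main Building Blocks}\label{sec:blocks}

In Section~\ref{sec:irreducible} we find either a hard string or a product $UV^\T$ whose rank cannot be lowered with a certifiably small error. In Section~\ref{sec:converse} we convert rigid matrices into hard data structure problems.

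\subsection{Irreducible Products}\label{sec:irreducible}

For matrices $X,Y$ with columns $X_1,\dots,X_w$ and $Y_1,\dots,Y_w$, let
\[
\cost(X,Y)=\sum_{l=1}^w|X_l|\cdot|Y_l| .
\]
Then $|XY^\T|\le\cost(X,Y)$. The cost can be computed in one pass over $X$ and $Y$, and it is additive when pairs are placed side by side.

\begin{definition}[Reducible pairs]\label{def:reducible}
Let $0<\gamma<1$. A pair $U,V\in\F^{m\times w}$ is \emph{$\gamma$-reducible} if
\[
UV^\T=U'V'^\T+XY^\T,
\]
where $U',V'$ have at most $(1-\gamma)w$ columns, $X,Y$ have at most $w/\gamma$ columns, and $\cost(X,Y)\le m^2w^{-\gamma}$.
\end{definition}

Decompositions of this kind come from non-rigid factors.

\begin{lemma}\label{lem:product}
Let $U=L_1+S_1$ and $V=L_2+S_2$ be $m\times w$ matrices with $\rk(L_i)\le r_i$ and $|S_i|\le t_im$, and let $h>0$. Then $UV^\T=U'V'^\T+XY^\T$, where $U',V'$ have at most $r_1+r_2+h$ columns, $X,Y$ have $w$ columns, and $\cost(X,Y)\le m^2t_1t_2/h$.
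\end{lemma}

\begin{proof}
Write $S_2=H+Y$, where $H$ keeps the columns of $S_2$ with more than $t_2m/h$ non-zero entries and $Y$ keeps the others. Then $\rk(H)\le h$. With $X=S_1$,
\[
UV^\T=L_1V^\T+S_1(L_2+H)^\T+XY^\T .
\]
The first two terms have total rank at most $r_1+r_2+h$, and $\cost(X,Y)\le|X|\cdot t_2m/h$.
\end{proof}

\begin{theorem}\label{thm:irreducible}
For every constant $0<\gamma<1$ there is an oracle algorithm that, given $k$, runs in time $2^{O(k)}$ and outputs either a hard string, or a pair $U,V\in\F^{m\times w}$ with $2^k\le w\le m\le w^6$ that is not $\gamma$-reducible.
\end{theorem}

\begin{proof}
Set
\[
a=\lceil5/\gamma\rceil,\qquad r=2^{ak},\qquad m=r^6,\qquad \ell=(12a+2)k,
\]
so that $2^{\ell-k}=2^km^2$. We describe a verifier and then apply Lemma~\ref{lem:refuter} to it.

\smallskip\noindent\emph{The verifier.}
Write the input of $C$ as $(i,j,z)\in[m]\times[m]\times\{0,1\}^{2k}$. Form the circuit
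\[
C'(i,j)=\bigvee_{z}C(i,j,z),
\]
which has $O(2^{3k})$ gates. Each gate $g$ of $C'$ is assigned a matrix $L_g=U_gV_g^\T$ with $U_g,V_g\in\F^{m\times r}$. For an input gate, $L_g$ is its $0/1$ table of values. This table depends only on $i$ or only on $j$, so the verifier can write down a factorization. For a NAND gate, the proof supplies $U_g,V_g$ and two further matrices $X_g,Y_g\in\F^{m\times kr^2}$. Let $J$ be the all-ones matrix and let $\circ$ be the entrywise product. The verifier makes three tests.
\begin{enumerate}[label=(\alph*)]
\item For each NAND gate $g$ with inputs $g',g''$, it checks that $J-L_{g'}\circ L_{g''}=L_g+X_gY_g^\T$.
\item For each NAND gate $g$, it checks that $\cost(X_g,Y_g)\le2^{-4k}m^2$.
\item For the output gate $o$, it checks that $|L_o|\le m^2/4$.
\end{enumerate}

\noindent\emph{Running time.}
The matrix $L_{g'}\circ L_{g''}$ has a factorization with $r^2$ columns: on the left take the entrywise products of a column of $U_{g'}$ with a column of $U_{g''}$, and do the same on the right. So test (a) has the form $PQ^\T=0$, for known matrices $P,Q$ with $m$ rows and $O(kr^2)$ columns. Gaussian elimination finds bases for their row spaces in $O(mk^2r^4)$ operations, and it suffices to check that the two bases are orthogonal. Tests (a) and (b) therefore take
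\[
O(2^{3k}\cdot mk^2r^4)=O(2^{3k}k^2m^2/r^2)=O(m^2)
\]
operations in total. The same bound holds for the length of the proof. For test (c) the verifier computes $L_o$ in time $m^{2+o(1)}$ by Proposition~\ref{prop:mm}. The total time is $O(2^km^2)$, as required.

\smallskip\noindent\emph{Soundness.}
Suppose that tests (a) and (b) pass. Call $(i,j)$ \emph{bad} if some $X_gY_g^\T$ is non-zero there. By (b), at most $O(2^{3k})\cdot2^{-4k}m^2\le m^2/4$ positions are bad. By (a) and induction on the gates,
\begin{equation}\label{eq:correct}
L_g(i,j)\text{ is the value of $g$ on input }(i,j),\quad\text{for every $g$ and every $(i,j)$ that is not bad.}
\end{equation}
If (c) also passes, then $C'$ outputs $1$ on at most half of its inputs, and hence so does $C$. Thus we have a verifier in the sense of Definition~\ref{def:verifier}.

\smallskip\noindent\emph{Finding the pair.}
Run the algorithm of Lemma~\ref{lem:refuter}. If it returns a hard string, we are done. Otherwise it returns an unsatisfiable circuit $C$ with no proof. We try to write a proof for $C$, treating the gates of $C'$ in topological order.

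At a NAND gate $g$, begin with the factorization $J-L_{g'}\circ L_{g''}=UV^\T$ with $w=r^2+1$ columns. While $w>r$, ask the oracle for a decomposition as in Definition~\ref{def:reducible}. If there is none, output $(U,V)$; since $r<w\le r^2+1$, this pair has the required dimensions. If there is one, record $(X,Y)$ and continue with $(U',V')$. When $w\le r$, let $(U_g,V_g)$ be the current pair, and let $(X_g,Y_g)$ consist of the recorded pairs side by side. Pad all four matrices with zero columns.

The width decreases geometrically, so there are $O(k)$ steps for each gate. The recorded pairs have at most $(r^2+1)/\gamma^2\le kr^2$ columns in total. Their total cost is at most $O(k)\,m^2r^{-\gamma}\le2^{-4k}m^2$. So tests (a) and (b) pass at $g$.

Suppose that this process finished all the gates. Since $C'$ is unsatisfiable, \eqref{eq:correct} shows that $L_o$ vanishes outside the bad positions, so test (c) passes too. This would be a proof for $C$. Hence the process outputs a pair at some gate.
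\end{proof}

\subsection{From Rigidity to Data Structure Lower Bounds}\label{sec:converse}

We first show that two data structures suffice to lower the rank of a matrix by a constant factor.

\begin{lemma}\label{lem:step}
Let $K,b\ge1$ be integers, let $t\geq1$, and put $\theta=\frac{2K}{2K+1}$ and $\beta=(2K+1)b^3$. Given $V\in\F^{m\times w}$, a polynomial-time oracle algorithm outputs one of the following:
\begin{enumerate}[label=(\roman*)]
\item a matrix with at most $mw$ rows and $n\le w$ columns that has no $(Kn,t)$ data structure;
\item a decomposition $V=ZW+S$, where $Z$ has at most $\min(w,\theta w+\beta)$ columns, $W$ is $\beta$-sparse, and $S$ is $(tw/b)$-sparse.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $w=\beta$. Arrange the entries of the $i$th row of $V$ into three matrices
\[
P_i\in\F^{b^2\times Kb},\qquad Q_i\in\F^{Kb^2\times b},\qquad R_i\in\F^{b^2\times b}.
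\]
We ask the oracle for two data structures. If either does not exist, its problem is an output of type~(i).

The queries of the first problem are the columns of all the $P_i$. These are $mKb$ vectors in $\F^{b^2}$. A $(Kb^2,t)$ data structure for them gives a single matrix $C\in\F^{b^2\times Kb^2}$ such that
\[
P_i=CE_i\quad\text{for all }i,
\]
where $E_i\in\F^{Kb^2\times Kb}$ has at most $t$ non-zero entries in each column.

The queries of the second problem are the rows of all the matrices $R_i-CQ_i$. These are $mb^2$ vectors in $\F^b$. A $(Kb,t)$ data structure for them gives a single matrix $B\in\F^{Kb\times b}$ such that
\[
R_i-CQ_i=A_iB\quad\text{for all }i,
\]
where $A_i\in\F^{b^2\times Kb}$ is $t$-sparse.

Since $P_iB=CE_iB$, we have
\[
R_i=(P_i+A_i)B+C(Q_i-E_iB).
\]
So every triple $(P_i+A_i,\;Q_i-E_iB,\;R_i)$ lies in the subspace
\[
\left\{(P,\,Q,\,PB+CQ)\;:\;P\in\F^{b^2\times Kb},\ Q\in\F^{Kb^2\times b}\right\},
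\]
which has dimension $2Kb^3=\theta\beta$ and does not depend on $i$. We have $|A_i|\le tb^2$. Also $|E_iB|\le|E_i|\cdot b\le Ktb^2$, because $B$ has only $b$ columns. Hence each row of $V$ was changed in at most $(K+1)tb^2\le t\beta/b$ entries. Let the rows of $W$ be a basis of the subspace. This gives (ii), and $Z$ has $\theta\beta$ columns.

For general $w$, cut the columns of $V$ into $\lfloor w/\beta\rfloor$ blocks of width $\beta$ and a remainder $V_0$ of width less than $\beta$. Treat each block as above, and write $V_0=V_0I$. Placing the results side by side gives (ii), with $W$ block diagonal.
\end{proof}

When the lemma is iterated, later errors are multiplied by the earlier matrices $W$. We compensate by increasing $b$ quickly.

\begin{theorem}\label{thm:converse}
For every integer $K\ge1$ and every $0<\rho<1$ there are $0<\eps<1$ and a polynomial-time oracle algorithm with the following property. Given a $(\rho w,w^{1-\eps})$-row rigid matrix $V\in\F^{m\times w}$ with $w$ sufficiently large, it outputs a matrix with at most $mw$ rows and $n\le w$ columns that has no $(Kn,w^\eps)$ data structure.
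\end{theorem}

\begin{proof}
Let $\theta=\frac{2K}{2K+1}$, and let $d$ be the least integer with $\theta^d\le\rho/2$. Set
\[
\eps=\frac1{6\cdot5^d},\qquad t=w^\eps,\qquad b=\lfloor w^{3\eps}\rfloor,\qquad b_j=b^{5^{j-1}},\qquad\beta_j=(2K+1)b_j^3 .
\]
For large $w$ we have $b\ge2K+1$, so $\beta_j\le b_j^4$ and
\begin{equation}\label{eq:scales}
\beta_1\cdots\beta_{j-1}\le b^{5^{j-1}-1}=b_j/b .
\end{equation}
Let $Z_0=V$. For $j=1,\dots,d$, apply Lemma~\ref{lem:step} to $Z_{j-1}$ with parameter $b_j$. An output of type (i) is the desired matrix. Suppose instead that every call returns a decomposition $Z_{j-1}=Z_jW_j+S_j$. Then
\[
V=Z_dW_d\cdots W_1+\sum_{j=1}^dS_jW_{j-1}\cdots W_1 .
\]
The matrix $S_j$ is $(tw/b_j)$-sparse, so by~\eqref{eq:scales} each term of the sum is $(tw/b)$-sparse. The sum therefore has at most $dtw/b\le w^{1-\eps}$ non-zero entries per row. By~\eqref{eq:scales} again, $\beta_1+\dots+\beta_d\le\beta_1\cdots\beta_d\le b^{5^d}\le\sqrt w$. So $Z_d$ has at most $\theta^dw+\sqrt w\le\rho w$ columns. This contradicts the row rigidity of $V$.
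\end{proof}

\section{Data Structures and Rigidity}\label{sec:results}

\subsection{Linear Space}

We now combine the two building blocks. Theorem~\ref{thm:intro-ds} is the case $m=n^2$ of the following statement.

\begin{theorem}\label{thm:ds}
For every integer $K\ge1$ there are $\delta>0$ and a polynomial-time oracle algorithm such that the following holds for infinitely many $n$. Given $1^n$ and any $m$ with $4K^2n\le m\le n^2$, the algorithm outputs a matrix in $\F^{m\times n}$ that has no $\left(Kn,(m/n)^\delta\right)$ data structure.
\end{theorem}

\begin{proof}
Let $\eps$ be given by Theorem~\ref{thm:converse} for $K$ and $\rho=1/(4K)$. Put $c=24/\eps$.

\smallskip\noindent\emph{Step 1: polynomially many queries.}
We construct a matrix $M_0$ with $n=2^{\Theta(k)}$ columns and at most $n^c$ rows that has no $(Kn,n^{\eps/4})$ data structure.

Run the algorithm of Theorem~\ref{thm:irreducible} with $\gamma=\min(\eps/2,1/(2K))$. If it returns a hard string, Corollary~\ref{cor:hardstring} gives $M_0$. Otherwise it returns a pair $U,V\in\F^{m_0\times w}$ that is not $\gamma$-reducible, with $w=2^{\Theta(k)}$ and $m_0\le w^6$. If $U$ has no $(Kw,w^{\eps/3})$ data structure, take $M_0=U$. If it has one, find it and write $U=AB$. Then
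\[
UV^\T=A\widetilde V^\T,\qquad\text{where }\widetilde V=VB^\T\in\F^{m_0\times Kw}.
\]
We claim that $\widetilde V$ is $(w/4,(Kw)^{1-\eps})$-rigid. If it is not, apply Lemma~\ref{lem:product} to the pair $(A,\widetilde V)$ with
\[
r_1=0,\qquad t_1=w^{\eps/3},\qquad r_2=h=w/4,\qquad t_2=(Kw)^{1-\eps}.
\]
We obtain $UV^\T=U'V'^\T+XY^\T$, where $U',V'$ have at most $w/2$ columns, $X,Y$ have $Kw$ columns, and
\[
\cost(X,Y)\le4K\,m_0^2\,w^{-2\eps/3}\le m_0^2\,w^{-\gamma}.
\]
So $(U,V)$ would be $\gamma$-reducible, and the claim follows. Since $w/4=\rho\cdot Kw$, Theorem~\ref{thm:converse} applies to $\widetilde V$. Let $M_0$ be its output.

For either choice, $M_0$ has at most $Kw^7\le w^8$ rows, it has $n\le Kw$ columns, and it has no $(Kn,w^{\eps/3})$ data structure. In particular $n>w^{\eps/3}$. Hence $n=2^{\Theta(k)}$ and $w^8\le n^c$. Also $w^{\eps/3}\ge n^{\eps/4}$, so $M_0$ is as stated.

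\smallskip\noindent\emph{Step 2: reducing the number of queries to $m$.}
Let $\lambda=\lfloor m/(Kn)\rfloor$. The bounds on $m$ give $2\le\sqrt{m/n}\le\lambda\le n$. Let $j$ be the least integer with $\lambda^j\ge n^c$, so that $\lambda^j\le n^{2c}$. Put $t=\lambda^{\eps/(8c)}$, so that $t^j\le n^{\eps/4}$.

Pad $M_0$ with zero rows until it has $\lambda^jKn$ rows, and cut it into blocks of $\lambda Kn\le m$ rows. If every block has a $(Kn,t)$ data structure, find these and combine them into a factorization $M_0=A_1M_1$. Here $A_1$ is block diagonal and $t$-sparse, and $M_1$ has $\lambda^{j-1}Kn$ rows. Repeat with $M_1$, and so on. If $j$ rounds succeeded, $M_0=(A_1\cdots A_j)M_j$ would be a $(Kn,t^j)$ data structure, contrary to Step~1. So we meet a block with no $(Kn,t)$ data structure. Pad it to $m$ rows and output it. Since $t\ge(m/n)^{\eps/(16c)}$, the theorem holds with $\delta=\eps/(16c)$.
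\end{proof}

In the terminology of~\cite{DGW19}, the rows of this matrix form a sumset evasive set, and its column space has outer dimension greater than $Kn$ at sparsity $(m/n)^\delta$.

\subsection{Rigid Matrices}

\begin{theorem}\label{thm:rigid}
For every $0<\eps<1/2$ there is a $\PNP$ family of $\left((1/2-\eps)n,\;n^{1/2-\eps}\right)$-rigid matrices $M\in\F^{m\times n}$ with $n\le m\le n^6$.
\end{theorem}

\begin{proof}
Run the algorithm of Theorem~\ref{thm:irreducible} with $\gamma=\eps$. If it returns a hard string, use Corollary~\ref{cor:hardstring}. Otherwise it returns a pair $U,V\in\F^{m\times w}$ that is not $\eps$-reducible. Suppose that neither matrix is $((1/2-\eps)w,w^{1/2-\eps})$-rigid. Then Lemma~\ref{lem:product} with $h=\eps w$ lowers the number of columns to at most $(1-\eps)w$, with cost at most $m^2w^{-2\eps}/\eps\le m^2w^{-\eps}$. This is a contradiction. So one of $U,V$ is rigid, and the oracle tells us which.
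\end{proof}

For the same lengths $n$, this solves the remote point problem of~\cite{APY09} with an $\NP$ oracle. Given a subspace of dimension at most $(1/2-\eps)n$, some row of $M$ is at distance more than $n^{1/2-\eps}$ from it, and the oracle identifies such a row.

Because Theorem~\ref{thm:rigid} bounds the total number of changes, tiling turns it into a statement about square matrices.

\begin{corollary}\label{cor:square}
For all $0<\alpha<1/6$ and $\eps>0$ there is a $\PNP$ family of $N\times N$ matrices at distance at least $N^{2-\alpha/2-\eps}$ from every matrix of rank at most $N^\alpha$.
\end{corollary}

\begin{proof}
By slightly increasing $\alpha$ and decreasing $\eps$, we may assume that both are rational and that $\eps\le1/6$. Take $M$ from Theorem~\ref{thm:rigid}, and let $N=\lfloor(n/3)^{1/\alpha}\rfloor$. For large $n$ we have $N\ge n^6\ge m$ and $n/4\le N^\alpha\le n/3$. Place $\lfloor N/m\rfloor\cdot\lfloor N/n\rfloor\ge N^2/(4mn)$ disjoint copies of $M$ in an $N\times N$ matrix, and fill the rest with zeros. To lower its rank to $N^\alpha$, one must change more than $mn^{1/2-\eps}$ entries in each copy. The total is at least $N^2n^{-1/2-\eps}/4\ge N^{2-\alpha/2-\eps}$.
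\end{proof}

\subsection{Polynomial Space}

Over the reals, many vectors can be tested for being zero at once by summing their squared norms. Williams~\cite{Wil18} used sums of squares in this way within the algorithmic method, and so do~\cite{CGGM26}. Here the test gives a simpler verifier, which tolerates any polynomial space.

Call a factorization $M=AB$ of a $0/1$ matrix an \emph{$(s,t)$ group structure} if $B$ is a real matrix with $s$ rows, and $A$ is a $t$-sparse integer matrix whose entries have absolute value at most $2^t$.

\begin{theorem}\label{thm:group}
For every integer $c\ge1$ there is a $\PNP$ family of matrices $M\in\{0,1\}^{m\times n}$, with $m\le n^{O(c)}$, that have no $(n^c,n^{1/10})$ group structure.
\end{theorem}

\begin{proof}
Given $A$ and $M$, the equation $AB=M$ is a linear system for $B$. By Cramer's rule, if an $(n^c,n^{1/10})$ group structure exists, there is one in which $B$ is rational and has total bit length $n^{O(c)}$. This bound does not depend on $m$.

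Let $t=2^k$, $n=t^{10}$ and $\ell=c_1k$, where $c_1=O(c)$ is sufficiently large. Write the input of a circuit $C$ as $(i,j)$ with $j\in\{0,1\}^{10k}$. Let $M_C$ have a row for each pair $(i,g)$, where $g$ is a gate, and a column for each $j$. Its entry is the value of $g$ on input $(i,j)$. This matrix has $n$ columns and at most $2^{\ell-9k}$ rows.

A proof for $C$ consists of matrices $A,B$ of the above form, with $A$ given by its non-zero entries. The verifier checks three kinds of conditions on the rows of $AB$. The row of an input gate must be the correct constant vector or coordinate function of $j$. The row of a NAND gate must be the all-ones vector minus the entrywise product of the rows of its two inputs. The row of the output gate must be zero. These conditions hold for all $i$ if and only if $AB=M_C$ and $C$ is unsatisfiable.

To check them quickly, form a matrix $H$ whose rows are the all-ones vector, the $10k$ coordinate functions of $j$, the rows of $B$, and the entrywise products of pairs of rows of $B$. Each condition has the form $eH=0$, where the integer row vector $e$ is computed from $A$ and has $O(t^2)$ non-zero entries of $O(t)$ bits each. The verifier accumulates $\Gamma=\sum_e e^\T e$, in time $2^{\ell-9k}t^6k^{O(1)}=2^{\ell-3k}k^{O(1)}$. All the conditions hold if and only if
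\[
\operatorname{tr}(H^\T\Gamma H)=\sum_e\|eH\|_2^2=0,
\]
and this is decided in time $n^{O(c)}\le2^{\ell-k}$. So we have a verifier.

Apply Lemma~\ref{lem:refuter}. If it returns an unsatisfiable circuit $C$ with no proof, then $M_C$ has no $(n^c,t)$ group structure, and we output it. Suppose that it returns a hard string. For a suitable $c_2=O(c)$ and every large even $n'$, an $(n'^c,n'^{1/10})$ group structure for an $n'^{c_2}\times n'$ matrix can be described with $p=n'^{c_2+1}/2$ bits. Let $G$ map a description to the $2p$ bits that indicate the non-zero entries of $AB$. This circuit has size $n'^{O(c)}$. For $n'$ a sufficiently small power of $2^k$, Lemma~\ref{lem:avoid} finds a $0/1$ matrix outside its range, and we output that matrix.
\end{proof}

\appendix
\section{Proofs of Some Known Results}\label{app:known}

Neither argument in this appendix is new. We include them because the statements in the literature are parameterized differently.

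\begin{proof}[Proof of Lemma~\ref{lem:avoid}]
Let $f\colon\{0,1\}^j\to\{0,1\}$ be the given string. In the complete binary tree of depth $j$, label the leaf $x$ by $f(x)0^{p-1}$. Working upwards, use the oracle to label each internal node by a $G$-preimage of the concatenated labels of its children. If some concatenation has no preimage, output it.

This must happen. Otherwise we could compute $f(x)$ from the label of the root by applying $G$ a total of $j$ times, each time keeping the half selected by the next bit of $x$. Since $\sigma\ge p$, that circuit has size $O(\sigma j)$, contrary to the assumption on $f$.
\end{proof}

Lemma~\ref{lem:refuter} needs the following form of the PCP theorem. The choice of machine model changes nondeterministic time only by polylogarithmic factors~\cite{GS89}.

\begin{theorem}[\cite{BGHSV05,BV14}]\label{thm:pcp}
Let $\cL$ be decidable in nondeterministic time $T=T(|x|)\ge|x|$. Given $x$, one can compute an oracle circuit $D_x$ in time $(|x|+\log T)^{O(1)}$, where the exponent is an absolute constant. The circuit and each of its oracle gates have $\log T+O(\log\log T)$ inputs. If $x\in\cL$, then for some oracle $P$ the circuit $D_x^P$ accepts all inputs. If $x\notin\cL$, then for every $P$ it accepts at most a third of its inputs.
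\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:refuter}]
We use the diagonalization of Fortnow and Santhanam~\cite{FS16} and the binary search of~\cite{CLW20}. Let $\kappa>0$ be a sufficiently small rational constant and let $\nu=\lceil2^{\kappa k}\rceil$. Call a circuit \emph{small} if its size is at most $\sqrt\nu$. Two small circuits can be described with $\nu$ bits, and a truth table of length at most $2^\ell$ that has no small circuit is a hard string.

\smallskip\noindent\emph{A diagonal language.}
An \emph{instance} is a pair $x=(\cM,u)$, where $\cM$ is a program and $u\in\{0,\dots,2^\nu\}$. It is padded to length $2\nu$, which determines $k$. A string $y\in\{0,1\}^\nu$ is a \emph{witness} for $x$ if a fixed universal machine, running $\cM$ on $(x,y)$, accepts within $2^{\ell-k/2}$ steps. Identify the integers below $2^\nu$ with $\nu$-bit strings. Put $(\cM,u)$ in $\cL$ if either $u=2^\nu$, or
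\begin{center}
$u$ is not a witness for $(\cM,0)$, and $(\cM,u+1)$ has a witness.
\end{center}
This language is decidable in nondeterministic time $2^{\ell-k/2}k^{O(1)}$. So the circuit $D_x$ of Theorem~\ref{thm:pcp} has size $\nu^{O(1)}$ and at most $\ell$ inputs. For a small circuit $\widehat P$, let $C_{x,\widehat P}$ be the negation of $D_x^{\widehat P}$, with unused inputs added so that it has exactly $\ell$. Its size is $\nu^{O(1)}\le2^k$.

\smallskip\noindent\emph{A program for it.}
Let $\cM_0$ be the following program. On input $(x,y)$ it reads $y$ as a pair of small circuits $(\widehat P,\widehat\pi)$, and rejects if they do not have the right numbers of inputs. It computes the truth table $\pi$ of $\widehat\pi$, which has length $2^{\ell-k}$, and runs the verifier on $(C_{x,\widehat P},\pi)$. On the universal machine this takes at most $2^{\ell-k}\nu^{O(1)}\le2^{\ell-k/2}$ steps.

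Write $x_u=(\cM_0,u)$. If $x_u\notin\cL$, every circuit $C_{x_u,\widehat P}$ outputs $1$ on at least two thirds of its inputs, and the verifier rejects it. So every $x_u$ that has a witness lies in $\cL$.

It follows that $x_0$ has no witness. If it had one, then by induction on $u$ every $x_u$ would have a witness and lie in $\cL$. By the definition of $\cL$, no $u<2^\nu$ would then be a witness for $x_0$, a contradiction.

\smallskip\noindent\emph{The algorithm.}
We first find an instance $x\in\cL$ with no witness. If $x_{2^\nu}$ has no witness, take $x=x_{2^\nu}$. Otherwise a binary search with $O(\nu)$ oracle queries finds $u$ such that $x_u$ has no witness and $x_{u+1}$ has one. Then $x=x_u$ lies in $\cL$.

Use the oracle to find a truth table $P$ for which $D_x^P$ accepts all inputs. If $P$ has no small circuit, output $P$. Otherwise find a small circuit $\widehat P$ for it. The circuit $C=C_{x,\widehat P}$ is unsatisfiable. If $C$ has no proof, output $C$. Otherwise find a proof $\pi$ and output it. This is a hard string, since a small circuit $\widehat\pi$ for it would make $(\widehat P,\widehat\pi)$ a witness for $x$. Every step takes time $2^{O(k)}$ with the oracle.
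\end{proof}

\end{document}
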